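\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Crossing arcs of alternating links have bounded length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thistlethwaite conjectured that the crossing arcs of hyperbolic alternating knots have universally bounded length. We prove that such a bound exists, for all hyperbolic alternating links and with no restriction on twist regions, Conway spheres or the sizes of regions. It follows that each cusp of an alternating link has area at least a constant times the number of twist regions visited by its own component. The proof studies the areas of the disks that the checkerboard surfaces cut out of the sphere at infinity.
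\end{abstract}

\maketitle

\section{Introduction}

An alternating diagram determines the hyperbolic structure on the complement of its link, and much work has gone into reading the geometry from the diagram. The volume is comparable to the number of twist regions \cite{La}. For a knot, so is the area of the maximal cusp \cite{LP1}; it was in order to prove this that Lackenby and Purcell introduced their twisted checkerboard surfaces \cite{LP2}. These estimates are averages over the whole diagram. They do not control the geometry at any particular crossing.

The basic local question is due to Thistlethwaite. On the evidence of computer experiments, he conjectured that the crossing arcs of alternating knots have universally bounded length; see \cite[Section~1]{LP1} and \cite[Section~5]{FKP3}. Lackenby and Purcell pointed out that the conjecture would imply their theorem on cusp area, and they offered that theorem as evidence for it. Their argument finds many short arcs, but does not show that these are crossing arcs.

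In this paper we prove that a universal bound exists. We first fix the terminology needed to state the result.

\subsection{Definitions}

Let $K$ be a hyperbolic link with a reduced alternating diagram. By \cite{Me2}, the diagram is connected and prime, and it is not the standard diagram of a $(2,q)$--torus link. A \emph{twist region} is a maximal string of bigons, or a crossing that lies on no bigon. The diagram is \emph{twist reduced} if, whenever two regions are opposite one another at two different crossings, those crossings are joined by a string of bigons running between the two regions. This can always be arranged by flypes \cite{LP2}.

The \emph{standard cusp} of a component of $K$ is the cusp neighborhood on whose boundary the meridian has length $1$. By Shimizu's lemma, the standard cusps have embedded and disjoint interiors.

\begin{define}
The \emph{crossing arc} at a crossing is the vertical arc from the overstrand to the understrand. It is homotopic to a geodesic \cite{TT}, and a lift of this geodesic to $\HH^3$ joins two horoballs covering standard cusps. The \emph{length} of the crossing arc is the distance between these horoballs.
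\end{define}

For a knot, the maximal cusp contains the standard one. So an upper bound for this length is also an upper bound for the length used in \cite{LP1}.

\subsection{Lengths and areas}

The main result is the following.

\begin{theorem}\label{thm:main}
There is a constant $L_0$ such that every crossing arc, in every reduced alternating diagram of a hyperbolic link, has length at most $L_0$.
\end{theorem}

Equivalently, the crossing labels of Thistlethwaite and Tsvietkova \cite{TT} are uniformly bounded away from zero. Thistlethwaite also proposed the value $\log 8$ for the bound. We do not prove that part of his conjecture, and we make no attempt to compute $L_0$.

Because Theorem~\ref{thm:main} holds at every crossing, it gives information about each component of a link separately.

\begin{theorem}\label{thm:cusp}
There is a constant $c>0$ with the following property. Let $K$ be a hyperbolic link with a prime, twist reduced alternating diagram, and suppose that a component of $K$ passes through $n$ twist regions. Then the boundary of its standard cusp has area at least $cn$, and every slope on it other than the meridian has length at least $cn$.
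\end{theorem}

For knots this gives a new proof of the lower bound in \cite{LP1}, though without an explicit constant. Earlier bounds of this kind were found for highly twisted knots \cite{Pu} and for $2$--bridge links \cite{FKP1}, and the method of \cite{LP1} has been extended to alternating knots on surfaces \cite{Ba}.

\subsection{The method}

Each lift of a checkerboard surface divides the sphere at infinity into two disks. Agol used these disks to study subgroups generated by two meridians; see \cite{SS}. We study their areas.

Suppose that one crossing arc is very long. We divide the vertices of the top polyhedron by a random circle, do the same for the bottom polyhedron, and compare the two partitions in the diagram. A count with signs shows that the long arc must be balanced by other long arcs. Repeating this gives nested families of disks. We then find disjoint disks of larger total area than is available.

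The general plan of assuming an extreme degeneration and following it to a contradiction is familiar from Kahn's work on a priori bounds \cite{Ka}. Areas of disjoint disks also underlie uniform estimates for circle patterns, such as those of \cite{LZ}. Here the disks are not round, and most of the work lies in showing that they are not too thin.

\section{Walls and disks}\label{sec:walls}

In this section we set up notation, state three propositions, and deduce Theorem~\ref{thm:main} from them. We write $a\lesssim b$ or $a=O(b)$ when $|a|\le Cb$ for a universal constant $C$, and $a\asymp b$ when $a\lesssim b\lesssim a$.

Write $S^3\smallsetminus K=\HH^3/\Gamma$, and let $S^2$ be the sphere at infinity. For $x\in\HH^3$, let $\omega_x$ be the visual probability measure on $S^2$. The \emph{visual distance} $|ab|_x$ is the angle between $a$ and $b$ at $x$, divided by $\pi$. It is the probability that a random hemisphere contains exactly one of $a$ and $b$. We will often use the standard estimates
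\begin{equation}\label{eq:visual}
\omega_x\ge e^{-2d(x,y)}\omega_y,\qquad
|ab|_x\asymp e^{-d(x,(a,b))}\asymp\frac{\operatorname{height}(x)\,|a-b|}{|x-a|\,|x-b|},
\end{equation}
where $(a,b)$ is the geodesic from $a$ to $b$ and the last expression refers to the upper half-space model.

\subsection{Polyhedra}

Color the regions of the diagram black and white. The two checkerboard surfaces meet in the crossing arcs, and they cut $S^3\smallsetminus K$ into a top and a bottom ideal polyhedron \cite{Me1}. From now on, \emph{polyhedron}, \emph{face} and \emph{edge} refer to the lift of this topological decomposition to $\HH^3$. Each edge \emph{belongs} to a crossing and has an \emph{over tip} and an \emph{under tip} in $S^2$. Four polyhedra surround it. We use the following standard properties; see \cite{La,SS}.
\begin{enumerate}
\item[(P1)] The boundary of each polyhedron is a copy of the diagram. Each face is shared by a top and a bottom polyhedron, and the two copies of the region are identified by a rotation through one notch.
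\item[(P2)] A face has one side for each corner of its region. When directed from over tip to under tip, the sides form a directed cycle.
\item[(P3)] Each polyhedron has two edges belonging to each crossing, called \emph{partners}. In a top polyhedron, partners have the same over tip and differ by the meridian fixing it. In a bottom polyhedron the same holds with the under tip. The four corners at a crossing correspond to the four ways of choosing one of the top edges and one of the bottom edges.
\item[(P4)] The polyhedra at a parabolic fixed point meet a horosphere in a square grid, on which the meridian acts by a unit diagonal translation.
\end{enumerate}

In \emph{standard coordinates} for an edge, the over tip is $\infty$, the under tip is $0$, and the meridians fixing them are
\[ \mu(z)=z+1,\qquad \nu(z)=z/(\kappa z+1). \]
Then $|\kappa|=e^L$, where $L$ is the length of the crossing arc. The \emph{neck} of the edge is the part of the geodesic $(0,\infty)$ between heights $e^{-L}$ and $1$. A point $x\in\HH^3$ projects to this geodesic at height $|x|$, its Euclidean norm.

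\begin{lemma}\label{lem:flype}
A flype does not change the set of lengths of the crossing arcs.
\end{lemma}

\begin{proof}
The flype carries crossing arcs to crossing arcs, except at the crossing that is moved past the tangle. The Wirtinger presentation shows that $\Gamma$ lifts to $\mathrm{SL}_2(\mathbb C)$ with every meridian of trace $2$. The loop around the two strands joining this crossing to the tangle is $\mu^{\pm1}\nu^{\pm1}$, which has trace $2\pm\kappa$. It is freely homotopic, along the boundary of the tangle, to the corresponding loop after the flype. So $|\kappa|$ is unchanged.
\end{proof}

We therefore assume from now on that the diagram is twist reduced.

\subsection{Chains}

A \emph{wall} is a lift of a checkerboard surface. Walls of the same color are disjoint. The walls correspond to the hyperplanes of the square complex dual to the polyhedra. Each vertex link of this complex is the dual graph of the diagram, which is simple and bipartite, so the complex is CAT(0). Standard properties of hyperplanes \cite{Sa} give the following.
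\begin{itemize}
\item Distinct faces of a polyhedron lie in distinct walls, and these walls meet only if the faces share an edge.
\item Two walls meet in at most one edge.
\item If finitely many walls pairwise contain faces of a common polyhedron, then they all do (the Helly property).
\end{itemize}

The checkerboard surfaces are quasifuchsian \cite{Ad,FKP2}. Hence each wall limits on a Jordan curve of measure zero, and its two sides limit on the two open \emph{disks} bounded by this curve \cite[Corollary~3.2]{SS}. Disjoint half-spaces have disjoint disks, and nested half-spaces have nested disks.

For a face $f$ of a polyhedron $Q$, let $U_f$ be the disk of the wall through $f$ on the side away from $Q$. Faces of the same color have disjoint disks. For an edge $e$ of $Q$, let $B(Q,e)$ and $W(Q,e)$ be the disks of the black and white walls through $e$, on the side \emph{containing} $Q$.

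\begin{define}
A \emph{chain} of length $n$ is a sequence $(Q_0,e_0),\dots,(Q_n,e_n)$, with $e_j$ an edge of the polyhedron $Q_j$, such that $e_{j+1}$ is an edge of $Q_j$ sharing no face with $e_j$, and $Q_{j+1}$ is diagonally opposite $Q_j$ at $e_{j+1}$. A point \emph{sees} an edge if it projects into the neck at distance at least $10$ from both ends. A chain is \emph{visible} if some point sees all of its edges.
\end{define}

The \emph{black disks} $B(Q_j,e_j)$ of a chain are nested. Indeed $B(Q_{j+1},e_{j+1})=U_f$, where $f$ is the black face of $Q_j$ at $e_{j+1}$. If two chains start with the same black disk, then their $n$th black disks are equal or disjoint; if they are equal, so are all the earlier ones.

\begin{prop}\label{prop:diverge}
Let $J=1000$. Suppose that two visible chains of length $J$ start with the same black disk and with disjoint white disks, and that their initial edges are equal or are sides of one black face. Then their final black disks are disjoint.
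\end{prop}

In particular, if two visible chains have the same initial term and differ at step $j$, then their black disks at step $j+J$ are disjoint.

\begin{prop}\label{prop:fat}
There are constants $R_0$ and $c>0$ with the following property. If $x$ lies on a neck of length at least $3R_0$, and $U$ is a disk of either wall through the corresponding edge, then $\omega_x(U)\ge c$.
\end{prop}

\begin{prop}\label{prop:long}
For each $T_0$ there is a $T$ with the following property. Let $e$ be an edge of a polyhedron $Q$, and let $I$ be a segment of length $T$ in its neck. Then $Q$ has an edge, sharing no face with $e$, whose neck contains a segment of length $T_0$ lying within distance $1/T_0$ of $I$.
\end{prop}

These are proved in Sections~\ref{sec:squares}, \ref{sec:thin} and~\ref{sec:long}. Assuming them, we can prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $n$, and suppose that an edge $e_0$ has a neck that is very long in terms of $n$. Apply Proposition~\ref{prop:long} repeatedly, each time to the segment last obtained, to build a chain $(Q_j,e_j)$ of length $nJ$. Let $B_j$ be its black disks.

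For $j=0,J,\dots,(n-1)J$ in turn, let $Q_j^*$ be the other polyhedron at $e_j$ with black disk $B_j$. Project the segment last obtained to the neck of $e_j$, and continue in the same way to build a chain of length $J$ starting at $(Q_j^*,e_j)$. Let $Z_j$ be its final black disk.

We have used Proposition~\ref{prop:long} only $2nJ$ times. So we may arrange that all the necks have length at least $3R_0$, and that the midpoint $x$ of the last segment sees every edge and lies within distance $1$ of its neck. By Proposition~\ref{prop:diverge}, $Z_j\subset B_j\smallsetminus B_{j+J}$, so the $n$ disks $Z_j$ are disjoint. By Proposition~\ref{prop:fat} and \eqref{eq:visual}, each has $\omega_x(Z_j)\ge ce^{-2}$. This is impossible if $n>e^2/c$.
\end{proof}

\section{Squares and twist regions}\label{sec:squares}

In this section we prove Proposition~\ref{prop:diverge}. Call two edges \emph{equivalent} if they are related by a sequence of moves of two kinds: replacing one side of a bigon face by the other, and applying a meridian that fixes a tip. In any one polyhedron, all edges belonging to a given twist region are equivalent.

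\begin{lemma}\label{lem:inequiv}
No two edges of a visible chain are equivalent.
\end{lemma}

\begin{proof}
Use standard coordinates for an edge $e$ of the chain. An edge equivalent to $e$ has the form $\gamma e'$, where $\gamma\in\langle\mu,\nu\rangle$ and $e'$ is joined to $e$ by bigon faces. So $e'$ has the same neck as $e$ and lies in a wall with it. Distinct edges of a chain lie in distinct walls, so we may assume $\gamma\ne1$. Nontrivial powers of $\mu$ send $\{|x|<1/2\}$ into $\{|x|>1/2\}$, and nontrivial powers of $\nu$ send $\{|x|>2e^{-L}\}$ into $\{|x|<2e^{-L}\}$. By ping-pong, $x$ and $\gamma^{-1}x$ cannot both see $e$.
\end{proof}

A \emph{square} is a polyhedron together with a cycle of four distinct faces, its \emph{sides}, each sharing an edge with the next. Two squares in different polyhedra are \emph{neighbors} across a common side if they use the same two edges of it. A side is \emph{sharp} if its two edges share a vertex, and \emph{blunt} otherwise. The next lemma is a version of \cite[Lemma~7]{La}.

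\begin{lemma}\label{lem:blunt}
If two squares are neighbors across a blunt side, then the sides opposite to it are blunt and correspond to the same region. If a square has neighbors across all four sides, then opposite sides are both sharp or both blunt, and at least one opposite pair is sharp.
\end{lemma}

\begin{proof}
Let the first square have regions $f,g,f',g'$, with $g$ blunt. By (P1), the second has regions $f_1,g,f_1',g''$, where $f,f_1,f',f_1'$ are distinct and occur in this cyclic order around $g$. In the dual graph of the diagram, the paths $fg'f'$ and $f_1g''f_1'$ must meet. So $g''=g'$. The regions $f_1$ and $f_1'$ are then common neighbors of $g$ and $g'$, one on each side of the cycle $fgf'g'$, and $g'$ is blunt in both squares.

If $f$ were also blunt, with a neighbor across it, then $f$ and $f'$ would have a common neighbor $g_1$ on the same side of the cycle as $f_1$. The disjoint paths $gf_1g'$ and $fg_1f'$ would have to cross.
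\end{proof}

Consider a twist region with crossings $c_1,\dots,c_n$, where $n\ge2$. Two regions, its \emph{flanks}, have corners at all of these. The remaining corners lie in regions $V_0,\dots,V_n$, with $c_k$ between $V_{k-1}$ and $V_k$. These are bigons, except for the \emph{end regions} $V_0$ and $V_n$. A \emph{twist square} is a square whose sides are the two flanks and two of the $V_k$.

By (P1), passing to a neighbor across one flank replaces each side $V_k$ by $V_{k+1}$, and passing across the other replaces it by $V_{k-1}$, as long as the index stays between $0$ and $n$. If both indices do, then the neighbor has a bigon side and is again a twist square. Since the diagram is twist reduced, a square with two opposite sharp sides is either a twist square, or the link of a vertex with no bigon side.

\begin{proof}[Proof of Proposition~\ref{prop:diverge}]
Suppose that the final black disks agree. Then the chains have the same black walls $f_0,\dots,f_J$. Let $e_j,e_j'$ be their edges and $g_j,g_j'$ their white walls.

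\medskip
\underline{Step 1: An array of squares.} For $i<j$, the walls $g_i$ and $g_i'$ separate $e_j$ from $e_j'$. So they meet $f_j$ for all $j\ge i$. Draw the black walls as horizontal lines, with $j$ increasing upwards. Draw $\dots,g_1',g_0',g_0,g_1,\dots$ as vertical lines from left to right, drawing $g_0$ once if $g_0=g_0'$. The chains run along the two sloping sides of a V-shaped array. By the Helly property, each unit cell of the array is a square, and adjacent cells are neighbors. Row $j$ lies between $f_j$ and $f_{j+1}$.

\medskip
\underline{Step 2: End regions.} Suppose that a twist square $\Sigma$ of the array has the side $V_0$. Let $d_1$ be the unit step across that side and $d_2$ the unit step that increases indices. We claim that the following cannot all hold: $\Sigma$ lies below row $250$, the square $\Sigma+d_1$ is in the array, and $d_1+d_2$ points upwards.

Suppose that they do. The square $\Sigma_1=\Sigma+d_1+d_2$ has the bigon $V_1$ as a side, so it has both flanks as sides. The square $\Sigma+d_1$ does not, by (P1), since $V_0$ is not a bigon. By Lemma~\ref{lem:blunt}, the side common to these two squares is sharp. So the fourth side of $\Sigma_1$ is $V_0$ or $V_2$. It is not $V_2$, as otherwise $\Sigma+d_1$ would have the side $V_1$ and hence both flanks.

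Thus $\Sigma_1$ is the link of the vertex at $c_1$, with $V_0$ facing in the direction $d_1$. The argument can be repeated up to the top of the array. Consecutive squares $\Sigma_1,\Sigma_2,\dots$ are diagonally opposite at an edge belonging to $c_1$. So they are all links of one vertex, and its meridian translates them, and their walls, by $d_1+d_2$. This meridian carries $e_{333}$ to $e_{334}$, or $e'_{333}$ to $e'_{334}$, and fixes a tip of these edges. This contradicts Lemma~\ref{lem:inequiv}.

\medskip
\underline{Step 3: Twist squares.} Call a square \emph{central} if it lies below row $125$ and at least $20$ squares from each end of its row. We claim that no central square is a twist square.

Suppose first that one is, with black flanks. Number the $V_k$ so that indices increase upwards. By Step~2, neither white side is $V_0$. So the square below is a twist square, both of whose white sides are bigons. This continues to the bottom square of the column, except that the outer side of that square may be $V_0$. By Lemma~\ref{lem:blunt}, a square that has a bigon side and four neighbors is a twist square, so the same argument applies in the next column outwards.

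In this way we obtain five consecutive columns on one side, say the right, whose bottom squares are twist squares. The edges on their bigons are all equivalent. The outer side of each bottom square contains an edge $e_j$, so by Lemma~\ref{lem:inequiv} at most one of these sides is a bigon. Hence two consecutive bottom squares have outer side $V_0$. Their polyhedra are diagonally opposite at an edge belonging to $c_1$, so they differ by the meridian at the vertex $c_1$. In each of them, the edge of the chain is the side of $V_0$ at that vertex which does not belong to $c_1$. So these two edges are equivalent, a contradiction.

Now suppose that the flanks are white. By Step~2, the upper side is a bigon. So the square above is a twist square, and so is the one above that. In each of these three rows, number the $V_k$ so that the upper index is the smaller one, and move along the row in the direction that decreases indices. By Step~2 the upper index never reaches $0$. So we reach the end of the row through twist squares, and the lower side of the last one is a bigon. It contains an edge of one of the chains. This gives three equivalent edges, two of which lie in the same chain. Again this contradicts Lemma~\ref{lem:inequiv}.

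\medskip
\underline{Step 4: Conclusion.} By Lemma~\ref{lem:blunt} and Step~3, every central square is the link of a vertex and has no bigon side. Adjacent central squares therefore have the same vertex. So all the walls meeting central squares lie in the grid (P4) of a single parabolic point. Its meridian translates this grid along one of the two diagonals. Hence $e_{50}$ is equivalent to $e_{51}$, or $e'_{50}$ to $e'_{51}$, which is a final contradiction.
\end{proof}

\section{Partitions of the sphere}\label{sec:partitions}

Fix a top polyhedron $P$, a bottom polyhedron $P'$, and points $x,y\in\HH^3$. We look at $P$ from $x$ and at $P'$ from $y$, and primes will refer to the bottom. For each region $g$, let $\gamma_g\in\Gamma$ carry the face $g$ of $P'$ to the face $g$ of $P$. The disks $U_g$ and $\gamma_gU_g'$ are complementary. To work \emph{in the frame of $g$} is to transport everything attached to $P'$ by $\gamma_g$. Put
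\[ \eps_g=e^{-d(x,\gamma_gy)}. \]
Let $z_g$ be the endpoint of the ray from $x$ through $\gamma_gy$, and let $z_g'$ be the endpoint of the ray from $y$ through $\gamma_g^{-1}x$. We call these the \emph{centers} of $g$.

\subsection{Crossings}

Let $c$ be a crossing. Let $v_1,v_2$ be the under tips of its two edges in $P$, and put $\lambda=|v_1v_2|_x$. The \emph{leading} edge is the one for which $|x|$ is smaller in standard coordinates. Using those coordinates, put $t=\max(0,-\log|x|)$, and let $p$ be the point of $(0,\infty)$ at height $e^{-t}$. Define $v_1',v_2',\lambda',t'$ and the leading edge in $P'$ symmetrically, with over and under exchanged.

\begin{lemma}\label{lem:size}
We have $\lambda\asymp e^{-d(x,p)}$. If $t\ge1$, the tips of the partner of the leading edge are at visual distance $O(e^{-t}\lambda)$. If $f$ is a face of $P$ at the leading edge and $f'$ is the region opposite $f$ at $c$, then
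\[ \omega_x(U_f)\gtrsim\lambda^2\,\omega_p(U_f),\qquad \omega_x(U_f)+\omega_x(U_{f'})\gtrsim e^{-2t}\lambda^2. \]
\end{lemma}

\begin{proof}
We may take $v_1=0$ and $v_2=-1$, with $|x|\le|x+1|$. All but the last claim then follow from \eqref{eq:visual}. For the last, the disks $U_f$ and $\mu U_{f'}$ are complementary by (P4). The point $p_0$ at height $1$ on $(0,\infty)$ is moved a bounded distance by $\mu$. So $\omega_{p_0}(U_f)+\omega_{p_0}(U_{f'})\gtrsim1$, and $d(p,p_0)=t$.
\end{proof}

\subsection{A signed count}

Let $\alpha,\beta\colon S^2\to\{0,1\}$ be any functions, attached to $P$ and $P'$ respectively.

\begin{define}
Work in the frame of a region $g$. Take two points of the segment $[x,y]$ at distance $S>0$ from each other, and the planes perpendicular to the segment there. Let $Y$ be the closed round disk cut off by the plane nearer $x$, on the side of $y$. Let $X$ be the closed round disk cut off by the plane nearer $y$, on the side of $x$. We say that $g$ is \emph{$S$--separated} if the points can be chosen so that $\alpha$ has a constant value $a_g$ on $Y$ and $\beta$ has a constant value $b_g$ on $X$. In that case we put
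\[ \sgn(g)=\chi(g)(-1)^{a_g+b_g}, \]
where $\chi(g)$ is $1$ for black regions and $-1$ for white ones.
\end{define}

Note that $X\cup Y=S^2$, that $a_g=\alpha(z_g)$ and that $b_g=\beta(z_g')$. The closed half-spaces over the complements $Y^c$ and $X^c$ contain $x$ and $y$ respectively, and they are at distance $S$.

Suppose that every region is separated. For a corner of $g$ at a crossing $c$, let $o$ and $u$ be the over and under tips of the corresponding side, in the frame of $g$. Put
\[ I(c,g)=\chi(g)\,\big(a_g-\alpha(o)\big)\big(\beta(o)-\beta(u)\big), \]
and let $I(c)$ be the sum over the four corners at $c$. We call $c$ \emph{active} if $I(c)\ne0$.

If $I(c,g)\ne0$ then $o\notin Y$, so $\beta(o)=b_g$. Hence $u\notin X$, and so $\alpha(u)=a_g$. Thus both functions separate $o$ from $u$, and $I(c,g)=\sgn(g)$. This description is symmetric in the top and the bottom.

\begin{lemma}\label{lem:sum}
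$\sum_cI(c)=0$.
\end{lemma}

\begin{proof}
The terms involving $a_g$ cancel around each face, by (P2). By (P3), $\alpha(o)$ is the same at all four corners of a crossing. The two corners that use the same bottom edge have the same value of $\beta(o)-\beta(u)$ and opposite colors. So the terms involving $\alpha(o)$ cancel in pairs.
\end{proof}

\begin{lemma}\label{lem:active}
Suppose that $c$ is active and that its four corners are $S$--separated, where $S$ exceeds a universal constant. Let $L$ be the length of its crossing arc. Then:
\begin{enumerate}
\item\label{it:sign} $\sgn(g)=I(c)$ for all four corners $g$;
\item\label{it:cut} $\alpha(v_1)\ne\alpha(v_2)$ and $\beta(v_1')\ne\beta(v_2')$;
\item\label{it:gap} $L-t-t'\ge S-O(1)$;
\item\label{it:center} $|z_gv_1|_x\lesssim\lambda$ and $|z_g'v_1'|_y\lesssim\lambda'$ for all four corners $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Nonzero terms at adjacent corners have opposite signs. So some corner with a nonzero term is adjacent to one whose term is zero. Use standard coordinates in the frame of the first. By (P3), the four frames then carry the functions
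\[ (\alpha,\beta),\quad(\alpha^*,\beta),\quad(\alpha,\beta^*),\quad(\alpha^*,\beta^*), \]
where $\alpha^*=\alpha\circ\mu^{-1}$ and $\beta^*=\beta\circ\nu^{-1}$, and $x$ and $y$ are moved accordingly. Exchanging values if necessary, we have $\alpha(\infty)=\beta(\infty)=0$ and $\alpha(0)=\beta(0)=1$. So $(a,b)=(1,0)$ in the first frame. Its disks $X^c\subset Y$ are Euclidean disks containing $0$. The map $z\mapsto1/(\kappa z)$ exchanges the roles of top and bottom, so we may assume that the term in the second frame is zero.

Let $X_2,Y_2$ be the disks of the second frame. There $a=\alpha^*(\infty)=0$. Since $\alpha^*=1$ on $\mu Y$, we have $\mu Y\subset X_2$. The disk $\mu Y$ has larger radius than $X^c$, so it meets $X$, where $\beta=0$. Hence $b=0$ in the second frame. It follows that $0\notin X_2$, so $0\in Y_2$ and $\alpha^*(0)=0$.

Now $\alpha^*$ does not separate $0$ from $\infty$, so the term in the fourth frame is zero. As $c$ is active, the term in the third frame is zero too. By symmetry, $(a,b)=(1,1)$ there and $\beta^*(\infty)=1$. Thus
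\[ \alpha(-1)=0,\qquad\beta(-1/\kappa)=1, \]
which proves \eqref{it:cut}.

In the first frame, $Y^c$ contains $-1$ and $\infty$, and $X^c$ contains $0$ and $-1/\kappa$. So $L\ge S-O(1)$. We next use the following observation: if $z\in\HH^3\cup\mathbb C$ and $|z|\le1/2$, the geodesic from $z$ to $\pm1$ passes within $O(1)$ of each point of $(0,\infty)$ with height between $|z|$ and $1$. In each of the first two frames, $Y^c$ contains one of $\pm1$, and the half-space over it is at distance at least $S$ from the geodesic $(0,-1/\kappa)$. So every point $z$ of $Y^c$, or of that half-space, has
\begin{equation}\label{eq:norm}
|z|\gtrsim e^{S-L}.
\end{equation}
Symmetrically, in the first and third frames, $|z|\lesssim e^{-S}$ on $X^c$ and on the half-space over it.

In particular $\alpha^*$ vanishes at $0$ and $1/\kappa$. These points are separated by $\beta^*$, so one of them lies in the disk $Y$ of the fourth frame. Hence $a=0$ there, and symmetrically $b=1$. The four frames have
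\[ (a,b)=(1,0),\ (0,0),\ (1,1),\ (0,1), \]
which proves \eqref{it:sign}.

In every frame, then, $Y^c$ contains a point $w=\pm1$ and $X^c$ contains a point $w'=\pm1/\kappa$. The points $v_1,v_2$ appear as $0$ and $w$. Moreover $|x|\gtrsim e^{S-L}$ and $|y|\lesssim e^{-S}$. Statement \eqref{it:gap} follows once we know that in every frame
\[ \max(|y|,e^{-L})\lesssim e^{-S}\min(|x|,1). \]
This is already proved unless $|x|\le1/2$ and $|y|\ge2e^{-L}$. In that case the ray from $x$ to $w$ passes near $(0,\infty)$ at all heights between $|x|$ and $1$, and the ray from $y$ to $w'$ passes near it at height $|y|<1$. The rays are at distance at least $S$, so $|y|\lesssim e^{-S}|x|$.

Finally, $X^c\subset Y$ are concentric balls about $z_g$ when seen from $x$. Their radii have ratio $O(e^{-S})$, and $w\notin Y$. So $|z_gw'|_x\lesssim|w'w|_x$. By \eqref{eq:visual} and \eqref{eq:norm}, $|0w'|_x\lesssim|0w|_x=\lambda$. This proves the first half of \eqref{it:center}, and the second is symmetric.
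\end{proof}

\section{Random partitions}\label{sec:random}

We would like $\alpha$ and $\beta$ to be indicator functions of random hemispheres. The probability that $g$ fails to be separated would then be about $\eps_g\log(1/\eps_g)$, and we cannot sum the logarithms. We remove them by first collapsing a tiny ball around each center.

\begin{lemma}\label{lem:collapse}
Let $z_1,\dots,z_m\in S^2$ and $1\ge r_1\ge\dots\ge r_m>0$. Suppose that there are sets $A_i$, of measure $\gtrsim r_i^2$ and lying within $O(r_i)$ of $z_i$, such that no point is in more than two of them. Then there are integers $k_i\ge1$ with $\sum k_ir_i^2\lesssim\sum r_i^2$ for which the following holds. For every small $\delta$, there is a $(1+O(\delta))$--Lipschitz map $F\colon S^2\to S^2$ that moves points by $O(\delta r_1)$ and is constant on the ball of radius $\delta r_i/k_i^2$ about each $z_i$.
\end{lemma}

\begin{proof}
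Let $D_i$ be the ball of radius $r_i$ about $z_i$, and let $k_i$ be the number of $h\le i$ such that $D_h$ meets $D_i$. For fixed $h$, the sets $A_i$ with $i\ge h$ and $D_i\cap D_h\neq\emptyset$ lie within $O(r_h)$ of $z_h$. This gives the bound on $\sum k_ir_i^2$. Also $\sum k_i^{-2}\le2$, when the sum is over the balls $D_i$ containing any one point.

Put $F=\phi_1\circ\dots\circ\phi_m$, defining the maps in the order $\phi_m,\dots,\phi_1$. The map $\phi_i$ is supported on the ball of radius $r_i/2$ about $\phi_{i+1}\circ\dots\circ\phi_m(z_i)$. It collapses the concentric ball of radius $2\delta r_i/k_i^2$ to a point, and stretches the rest linearly along radii. So it is $(1+O(\delta/k_i^2))$--Lipschitz and moves points by $O(\delta r_i/k_i^2)$.

By downward induction on $i$, the map $\phi_{i+1}\circ\dots\circ\phi_m$ moves points by $O(\delta r_i)$, and so $\phi_i$ affects only the images of points of $D_i$. Multiplying the local Lipschitz constants shows that all these partial compositions are $(1+O(\delta))$--Lipschitz. The claims follow.
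\end{proof}

\begin{define}
A \emph{configuration} is $\sigma=(P,e,x;P',e',y)$, where $P,P',x,y$ are as before and $e\subset P$, $e'\subset P'$ are edges belonging to the same crossing. Its \emph{root regions} are the three regions whose face in $P$ contains $e$ or whose face in $P'$ contains $e'$. One of them does both, and in its frame $e=e'$. We say that $\sigma$ has \emph{depth} at least $R$ if, in this frame, the over end of the neck, the projection of $x$, the projection of $y$ and the under end of the neck occur in this order, with gaps at least $R$.
\end{define}

We write $\ell$ and $\ell'$ for the visual distances between the tips of $e$ and of $e'$, seen from $x$ and $y$. We call $\ell\ell'$ the \emph{mass} of $\sigma$. We write $B,W$ for $B(P,e),W(P,e)$, and similarly $B',W'$. The configuration is \emph{$\tau$--bounded} if
\[ \omega_x(B)+\omega_x(W)\le\tau\ell^2,\qquad\omega_y(B')+\omega_y(W')\le\tau\ell'^2. \]
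For a region $g$ that is not a root, $U_g$ lies in $B$ or $W$ according to its color, and likewise for $U_g'$.

Call such a region \emph{regular} if $\omega_x(U_g)$ and $\omega_y(U_g')$ are both less than $1/2$. At most eight are not. If $g$ is regular then, in its frame, there is a point $m_g\in[x,y]$ with $\omega_{m_g}(U_g)=1/2$. Put $r_g=e^{-d(x,m_g)}$ and $r_g'=e^{-d(y,m_g)}$, so that $\eps_g=r_gr_g'$. Most of $\omega_{m_g}$ lies within visual distance $O(r_g)$ of $z_g$. So, by \eqref{eq:visual},
\begin{equation}\label{eq:dense}
\text{the part of $U_g$ within $O(r_g)$ of $z_g$ has $\omega_x$--measure $\gtrsim r_g^2$,}
\end{equation}
and similarly on the bottom.

\begin{prop}\label{prop:cover}
Let $R$ be large and $E$ small, and put $S=\frac45\log(1/E)$. Suppose that $\sigma$ has depth at least $R$, is $E^{-1/10}$--bounded, and satisfies $\sum\eps_g\le E\ell\ell'$, where the sum is over the regions that are not roots.

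Then there are $(1+O(E))$--Lipschitz maps $F,F'$ of $S^2$, moving points by $O(\sqrt E\,\ell)$ and $O(\sqrt E\,\ell')$ respectively, with the following property. Let $\alpha$ and $\beta$ be the indicator functions of independent random hemispheres seen from $x$ and $y$, composed with $F$ and $F'$. Outside an event of probability
\[ O\big(e^{-R/4}+E^{1/10}\big)\,\ell\ell', \]
if $\alpha$ separates the tips of $e$ and $\beta$ separates those of $e'$, then there is an active crossing whose four corners are $S$--separated and are not root regions.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:collapse} with $\delta=E$ to the centers of the regular regions, on the top and on the bottom. By \eqref{eq:dense}, $\sum r_g^2\lesssim E^{-1/10}\ell^2$, which gives the bound on displacement. The probability that $\alpha$ is nonconstant on a given ball of radius $\rho$ is $O(\rho)$.

Work in the frame of $g$. Let $s$ be the least integer $s\ge0$ such that $\alpha$ is constant on the closed disk beyond the plane perpendicular to the ray from $x$ through $y$ at distance $s$ from $x$. Define $s'$ symmetrically using $\beta$. These are independent, and each is at least $j$ with probability $O(e^{-j})$. The region is $S$--separated unless $s+s'+S>\log(1/\eps_g)$.

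If $g$ is regular, the collapse ensures that $s\le\log(k_g^2/Er_g)+O(1)$, and similarly for $s'$. So only $O(\log(k_gk_g'/E))$ values of $s$ can lead to failure, and each contributes probability $O(e^S\eps_g)$. Now $\log(kk')\lesssim\log(1/E)+E\sqrt{kk'}$. By Cauchy--Schwarz and Lemma~\ref{lem:collapse}, $\sum\eps_g(k_gk_g')^{1/2}\lesssim E^{-1/10}\ell\ell'$. So the total probability of failure at regular regions is $O(E^{1/10})\ell\ell'$.

For any region, put $\theta^2=e^S\eps_g/\ell\ell'$. Failure implies $s>\log(1/\theta\ell)$ or $s'>\log(1/\theta\ell')$. The probability that this happens and both pairs of tips are separated is $O(\theta)\ell\ell'$. For the irregular regions, $\theta\le E^{1/10}$. For the root regions, the depth gives $\eps_g\lesssim e^{-R}\ell\ell'$. We ask only that these be $(R/2)$--separated, which costs $O(e^{-R/4})\ell\ell'$.

At a further cost of $O(e^{-R})\ell\ell'$, we may assume that $\alpha$ is constant within $Ce^{-R}\ell$ of each tip of $e$, for a suitable constant $C$, and similarly for $\beta$. Normalize both functions to be $0$ at the over tip and $1$ at the under tip. By Lemma~\ref{lem:size}, they do not separate the tips of the partners of $e$ and $e'$.

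In standard coordinates, the three root frames have the pairs of points $(x,y)$, $(\mu^{\pm1}x,y)$ and $(x,\nu^{\pm1}y)$. By \eqref{eq:visual}, each center lies in one of the balls just described, and the values $(a_g,b_g)$ are $(1,0)$, $(0,0)$ and $(1,1)$ respectively. So the three root regions have the same sign. The crossing $c$ of $e$ has exactly one nonzero term, and $I(c)$ equals this sign.

By Lemma~\ref{lem:sum}, there is an active crossing of the opposite sign. By Lemma~\ref{lem:active}\eqref{it:sign}, none of its corners is a root region.
\end{proof}

\section{Thin disks}\label{sec:thin}

In this section we prove Proposition~\ref{prop:fat}. Fix $R_0$, large compared with the universal constants so far and with those in Lemmas~\ref{lem:eps} and~\ref{lem:step}. For a given link, let $\Phi$ be the largest value of $1/\omega_x(U)$ over all $x$ and $U$ as in the proposition. It is finite, since there are finitely many necks modulo $\Gamma$.

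Suppose, for a contradiction, that $\Phi\to\infty$ along a sequence of links. Name the colors so that the maximum is attained by a black disk. Each statement below is asserted for $\Phi$ sufficiently large, with all other parameters fixed, and $o(1)$ refers to this limit.

A configuration is \emph{$\Lambda$--thin} if
\[ \omega_x(B)\le\Lambda\ell^2/\Phi,\qquad\omega_y(B')\le\Lambda\ell'^2/\Phi. \]
If it has depth at least $R_0$, then \eqref{eq:visual} and the definition of $\Phi$ give the reverse inequalities
\begin{equation}\label{eq:reverse}
\ell^2\lesssim\Phi\,\omega_x(B),\qquad\ell'^2\lesssim\Phi\,\omega_y(B').
\end{equation}
It is \emph{long} if its neck has length at least $\frac15\log\Phi$, and \emph{deep} if it has depth at least $\frac1{10}\log\Phi$. A \emph{child} of $\sigma$ is a configuration with the same points $x$ and $y$, obtained by extending each of $(P,e)$ and $(P',e')$ by one step of a chain. A point sees at most one of two partners, so a deep child is determined by its crossing, and hence by either of its edges.

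\subsection{Children}

\begin{lemma}\label{lem:eps}
Suppose that $\sigma$ is $\Lambda$--thin and $\tau$--bounded, with depth at least $R\ge R_0$ and neck of length $L$. Then, summing over the regions that are not roots,
\[ \sum\eps_g\lesssim\Big(\sqrt{\Lambda\tau/\Phi}+e^{-2R-L}\Big)\ell\ell'. \]
\end{lemma}

\begin{proof}
Arrange that $e=e'$, and let $c$ be the crossing. First consider the regions with a corner in the twist region of $c$. By (P3), the corresponding $\gamma_g$ lie in $\langle\mu,\nu\rangle$, and they are distinct because two polyhedra share at most one face. By (P4), only the root regions give powers of $\mu$ or $\nu$.

Suppose that $\gamma$ is an alternating product of $n\ge2$ powers of $\mu$ and $\nu$, with nonzero exponents $k_i$. Then $x$ is joined to $\gamma y$ by a broken geodesic that follows $n+1$ necks, of which $n-1$ are followed in full, and crosses $n$ horoballs between them. The segments in the necks are long and the angles are bounded below. So
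\[ e^{-d(x,\gamma y)}\le C^n\,\ell\ell'\,e^{-2R-(n-1)L}\prod k_i^{-2}. \]
The sum over all such $\gamma$ is $O(e^{-2R-L})\ell\ell'$.

Now let $g$ be any other region. We claim that the disks complementary to $B$ and $\gamma_gB'$ are disjoint. If $g$ is black, they lie on opposite sides of its wall. If $g$ is white, no black wall separates $P$ from $\gamma_gP'$, so the disks are disjoint unless they have the same wall. Such a wall would meet the face $g$ along an edge. The black regions at $e$ and $e'$ would then be opposite corners at a crossing of $g$. Since the diagram is reduced and twist reduced, this crossing would lie in the twist region of $c$. This proves the claim.

So $B\cup\gamma_gB'$ has full measure. By continuity, both disks have measure at least $1/2$ from some point of $[x,\gamma_gy]$. Hence $\eps_g^2\lesssim\omega_x(B)\omega_y(B')$, which deals with the irregular regions.

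For a regular region, one of $B$ and $\gamma_gB'$ has measure at least $1/2$ from $m_g$. Consider the regions for which $B$ does. Then $B$ has definite density in a ball of radius $O(r_g)$ about $z_g$. By the Vitali covering lemma, the union of these balls has measure $O(\omega_x(B))$. So \eqref{eq:dense} gives $\sum r_g^2\lesssim\Lambda\ell^2/\Phi$, while $\sum r_g'^2\lesssim\tau\ell'^2$. Now apply Cauchy--Schwarz. The other case is symmetric.
\end{proof}

The next lemma says that mass passes to thin children with almost no loss.

\begin{lemma}\label{lem:step}
Fix $\Lambda,\tau\ge1$ and $0<\eta<1$, and put $\Lambda^+=(C\Lambda/\eta)^2$ for a suitable universal $C$. Let $\sigma$ be long, $\Lambda$--thin and $\tau$--bounded, with depth at least $R\ge R_0$. Let $\cD$ be a collection of at most two balls in $S^2$. Let $\ell_\cD$ be the probability that a random great circle, seen from $x$, separates the tips of $e$ and stays $\eta\ell$ away from these balls. Then $\sigma$ has a family of children $\sigma_i$ such that:
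\begin{enumerate}
\item each is deep, $\Lambda^+$--thin and $\Lambda^+\tau$--bounded;
\item\label{it:mult} the ratios $\ell_i/\ell$ and $\ell_i'/\ell'$ agree to within a factor $\Lambda^+$, and any disk occurs as $B_i$, or as $B_i'$, for $O(\eta^{-8}\log^2\Lambda^+)$ values of $i$;
\item no child has both tips of its top edge in the same ball of $\cD$;
\item\label{it:mass} $\sum\ell_i\ell_i'\ge\big(\ell_\cD-\eta\ell-O(e^{-R/4})\ell\big)\ell'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:eps}, Proposition~\ref{prop:cover} applies with $E=\Phi^{-1/6}$ and $S=\frac2{15}\log\Phi$. Call a crossing a \emph{candidate} if it satisfies the conclusion of that proposition for some $\alpha$ and $\beta$. Its \emph{event} is that $\alpha(v_1)\ne\alpha(v_2)$ and $\beta(v_1')\ne\beta(v_2')$. By Lemma~\ref{lem:active}\eqref{it:center}, for any corner $g$ this event implies that $\alpha$ is nonconstant within $O(\lambda)$ of $z_g$ and that $\beta$ is nonconstant within $O(\lambda')$ of $z_g'$.

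Give a region that is not a root the weight $w_g=\Phi\,\omega_x(U_g)/\ell^2$ if it is black, and $w_g=\omega_x(U_g)/\tau\ell^2$ if it is white. Then $\sum w_g\le2\Lambda$. Define $w_g'$ similarly. For a candidate, put $q=\lambda/\ell$ and $q'=\lambda'/\ell'$. By Lemma~\ref{lem:active}\eqref{it:gap}, its neck has length at least $3R_0$ and contains $p$. So Lemma~\ref{lem:size} gives
\begin{equation}\label{eq:q}
q^2\lesssim w_f,
\end{equation}
where $f$ is the black face at the leading top edge. The same holds on the bottom.

Let $A$ be a large multiple of $\Lambda/\eta$. First discard the candidates with $q'\le q/A$. For a given $f$, these have $q\lesssim\sqrt{w_f}$ and $q'\lesssim\sqrt{w_f}/A$. So the union of their events has probability $O(w_f/A)\ell\ell'$. Discard those with $q\le q'/A$ in the same way. Next discard the candidates with $q\le\sqrt{w_g}/A$ for some corner $g$. These have $q'\le\sqrt{w_g}$, so for each $g$ we lose $O(w_g/A)\ell\ell'$. Do the same on the bottom. The total loss is $O(\Lambda/A)\ell\ell'$.

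A remaining candidate has $\omega_x(U_f)\le A^2\lambda^2/\Phi$ at both black corners. So $t\ge\frac12\log\Phi-O(\log A)$ by Lemma~\ref{lem:size}, and its leading top edge has visual length $(1+o(1))\lambda$. The same holds on the bottom. Its leading edges therefore define a child, which is deep by Lemma~\ref{lem:active}\eqref{it:gap}. This child satisfies (1) and the first part of (2).

If the random great circle stays $\eta\ell$ away from $\cD$, then $\alpha$ is constant within $\eta\ell/2$ of each ball. In that case no candidate whose leading top edge has both tips in one ball is active. So we may discard these too, provided we replace $\ell$ by $\ell_\cD$ in our lower bound for the probability of the union of the events.

Finally, call two candidates \emph{close} if their points $v_1,v_2$ agree to within $\eta_1$ times the smaller value of $\lambda$, and the same holds on the bottom. Here $\eta_1$ is a small multiple of $\eta$. Choose a maximal family of remaining candidates, no two of which are close. The union of the events of all candidates close to a given one has probability at most $(1+O(\eta_1))\lambda\lambda'$. This proves \eqref{it:mass}.

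The members of the family with $B_i=U_f$ have $w_f/A^2\le q^2\lesssim w_f$. So there are $O(\log^2A)$ possibilities for $(q,q')$ up to factors of $2$. For each of these, the four points $v_1,v_2,v_1',v_2'$ lie within $O(\lambda)$ or $O(\lambda')$ of the centers of $f$, which leaves room for $O(\eta^{-8})$ members. The bottom is symmetric.
\end{proof}

To begin, we need one long thin configuration. Take an edge and a disk attaining $\Phi$, the two polyhedra at that edge on the side of the disk, and two suitable points of the neck within $2R_0$ of the extremal point. This gives an $O(e^{4R_0})$--thin, $2$--bounded configuration of depth at least $R_0$. Lemma~\ref{lem:eps} allows us to take $E\asymp e^{-5R_0}$ in Proposition~\ref{prop:cover}, so that $S=4R_0-O(1)$. The candidates thus have necks longer than $3R_0$, and \eqref{eq:q} still holds. The proof above then leaves at least one candidate with $t,t'\ge\frac12\log\Phi-O_{R_0}(1)$. This gives a long thin child. From now on, constants may depend on $R_0$.

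Suppose that $(Q,e,x)$ satisfies $\omega_x(B(Q,e))\le\Lambda\ell^2/\Phi$, and that $x$ projects into the neck at least $\frac1{10}\log\Phi$ from both ends. Let $Q^*$ be the other polyhedron at $e$ with the same black disk. Let $x^*$ be the point of the neck at distance $R_0$ from the projection of $x$, towards the over end if $Q^*$ is a top polyhedron and towards the under end otherwise. Then $(Q,e,x)$ and $(Q^*,e,x^*)$ form a long configuration of depth at least $R_0$, which is $O(\Lambda)$--thin by \eqref{eq:visual}. We call it the \emph{companion} of $(Q,e,x)$.

\begin{lemma}\label{lem:area}
Let $\sigma$ be as in Lemma~\ref{lem:step}. The union of the top black disks of its $n$th generation descendants, through deep children, has $\omega_x$--measure at least $c(\Lambda,n)\,\ell^2/\Phi$, where $c(\Lambda,n)>0$. The same holds on the bottom.
\end{lemma}

\begin{proof}
For $n=0$ this is \eqref{eq:reverse}. Lemma~\ref{lem:step}, with $\eta=1/4$ and $\cD$ empty, gives children of total mass at least $\ell\ell'/2$. By \eqref{it:mult}, there is a subfamily with disjoint disks $B_i$ and with $\sum\ell_i^2\ge c(\Lambda)\ell^2$. Now use induction.
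\end{proof}

\begin{lemma}\label{lem:shrink}
For each $\Lambda$ there is an $N$ with the following property. There is no chain $(Q_j,e_j)$ of length $N$, together with a point $x$, such that $\omega_x(B(Q_0,e_0))\le\Lambda/\Phi$, every $e_j$ has visual length at least $1/\Lambda$, and $x$ projects into every neck at least $\frac1{10}\log\Phi$ from both ends.
\end{lemma}

\begin{proof}
Let $B_j$ be the black disks of such a chain. Apply Lemma~\ref{lem:area} with $n=J$ to the companion of $(Q_j,e_j,x)$, on the side of $Q_j^*$. This gives $Z_j\subset B_j$ with $\omega_x(Z_j)\ge c(\Lambda)/\Phi$. By Proposition~\ref{prop:diverge}, $Z_j$ misses $B_{j+J}$. So $Z_0,Z_J,Z_{2J},\dots$ are disjoint subsets of $B_0$, which bounds $N$.
\end{proof}

\subsection{Descendants}

Take the top edge of the long thin child found above, replace its point by the projection to the neck, and pass to the companion. The result is a long, $O(1)$--thin configuration $\sigma_0$ with $\ell=\ell'=1$. Let $x$ and $y$ be its points.

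Let $\Lambda_*$ be a large universal constant, and put
\[ \Lambda_0=\Lambda_*^2,\qquad\Lambda_{n+1}=\Lambda_n^8,\qquad\tau_0=2,\qquad\tau_{n+1}=\Lambda_{n+1}\tau_n. \]
Let $\cS_0=\{\sigma_0\}$. Let $\cS_{n+1}$ consist of all deep, $\Lambda_{n+1}$--thin, $\tau_{n+1}$--bounded children of members of $\cS_n$ that satisfy the following condition:
\begin{equation}\label{eq:prune}
\begin{gathered}
\text{the tips of the child's top edge do not both lie within}\\
\text{$\ell/\Lambda_n$ of the same tip of the parent's top edge.}
\end{gathered}
\end{equation}
Here $\ell$ refers to the parent. Suppose that we apply Lemma~\ref{lem:step} to a member of $\cS_n$, with $\Lambda\le\Lambda_n$ and $\eta\ge1/\Lambda_n$, and with $\cD$ the balls of radius $\eta\ell$ about its two top tips. Then the children lie in $\cS_{n+1}$, and they retain a proportion $1-O(\eta)-O(e^{-R/4})$ of the mass. The last term is $o(1)$ for $n\ge1$. It follows that $\cS_n$ has total mass at least $3/4$, for each fixed $n$.

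The constants $\Lambda_n$ grow quickly. The next lemma shows that a definite part of the mass keeps returning to a fixed degree of thinness.

\begin{lemma}\label{lem:return}
There is a universal $c>0$ with the following property. For each $n$ there is an $m>n$, independent of the link, such that $\cS_m$ contains a family of $\Lambda_*$--thin configurations with disjoint bottom black disks and with $\sum\ell'^2\ge c$.
\end{lemma}

\begin{proof}
Suppose that we have a family of $\Lambda$--thin members of $\cS_k$, where $\Lambda_*^2\le\Lambda\le\Lambda_k$. Apply Lemma~\ref{lem:step} as above for $J$ generations, with $\eta=1/\log\Lambda$. This loses a proportion $O(1/\log\Lambda)$ of the mass.

Consider the resulting configurations that have a given top black disk. Their ancestors in each generation also share a top black disk. By Proposition~\ref{prop:diverge}, they have the same ancestor in $\cS_k$. So by Lemma~\ref{lem:step}\eqref{it:mult}, there are at most $M=(\log\Lambda)^{O(1)}$ of them. All these disks lie in the top black disk of $\sigma_0$. With \eqref{eq:reverse}, this gives
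\begin{equation}\label{eq:energy}
\sum\ell^2\lesssim\Phi\sum\omega_x(B)\lesssim M,
\end{equation}
and the same holds on the bottom. The configurations with $\omega_x(B)>\sqrt\Lambda\,\ell^2/\Phi$ have $\sum\ell^2\lesssim M/\sqrt\Lambda$. By Cauchy--Schwarz, their mass is $O(M\Lambda^{-1/4})$. Discard them, and do the same on the bottom. We are left with a family of $\sqrt\Lambda$--thin members of $\cS_{k+J}$.

Start with $\cS_n$ and $\Lambda=\Lambda_n$, and repeat until the family is $\Lambda_*$--thin. The losses sum to $O(1/\log\Lambda_*)$, so the final mass is at least $1/2$. In the last round, $M$ is universal. So \eqref{eq:energy} and Cauchy--Schwarz give a universal lower bound for $\sum\ell'^2$. For each bottom black disk, keep the configuration with the largest $\ell'$.
\end{proof}

Each of these configurations gives up a definite amount of area.

\begin{lemma}\label{lem:gap}
There are universal constants $N$ and $c>0$ with the following property. If $m\ge1$ and $\sigma\in\cS_m$ is $\Lambda_*$--thin, then its bottom black disk has a subset $Z$, with $\omega_y(Z)\ge c\,\ell'^2/\Phi$, that misses the bottom black disks of all members of $\cS_{m+N}$.
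\end{lemma}

\begin{proof}
Let $\sigma^*$ be the companion of the bottom half $(P',e',y)$ of $\sigma$. Let $x^*$ be its top point, and let $\zeta$ be the over tip of $e'$. Say that a descendant of $\sigma^*$ \emph{points to $\zeta$} if its top edge has a tip within $1/16$ of $\zeta$, seen from $x^*$. Let $N_1$ be given by Lemma~\ref{lem:shrink} for a large multiple of $\Lambda_*$, and let $D_j$ be the ball about $\zeta$ of radius $\frac14-j/8N_1$.

\medskip
\underline{Step 1: Construction of $Z$.} Start with $\sigma^*$ in generation $0$. Whenever a configuration in generation $j<N_1$ points to $\zeta$, apply Lemma~\ref{lem:step} to it with $\cD=\{D_{j+1}\}$ and with $\eta$ small in terms of $N_1$.

For $j=0$ the tips are antipodal, so $\ell_\cD\ge1/5$, which outweighs the error $O(e^{-R_0/4})$. For $j\ge1$ one tip is within $1/16$ of $\zeta$ and the other is outside $D_j$. So $\ell_\cD\ge c(N_1)$, while the error from the depth is $o(1)$. In both cases the children retain a definite proportion of the mass.

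The configurations that point to $\zeta$ have top length at least $1/16$. So by Lemma~\ref{lem:shrink}, every branch reaches one that does not, by generation $N_1$. Follow all deep descendants of these to generation $N=N_1+J$, and let $Z$ be the union of their bottom black disks. Lemma~\ref{lem:area}, followed by the induction in its proof, gives $\omega_y(Z)\ge c\,\ell'^2/\Phi$. The constants do not depend on $m$, because $\tau$ affects only how large $\Phi$ must be.

\medskip
\underline{Step 2: Disjointness.} Let $\sigma_j^*$ be a configuration in generation $j$, on a branch that has pointed to $\zeta$ in all earlier generations. Suppose that it has the same bottom chain as a descendant $\sigma_j\in\cS_{m+j}$ of $\sigma$. We show that $\sigma_j^*$ points to $\zeta$.

Translate the top polyhedron of $\sigma_j$ onto that of $\sigma_j^*$, and let $x_j$ be the image of $x$. The two top edges belong to the same crossing, so they are now equal or partners. Let $\ell_j$ be the top length of $\sigma_j$. Write $\|\cdot\|_x$ for Euclidean distance in the ball model centered at $x$. We prove by induction that
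\begin{equation}\label{eq:point}
\|x_j-\zeta\|_{x^*}=o(1),\qquad\|x^*-w\|_{x_j}=o(\ell_j)
\end{equation}
for some tip $w$ of the top edge of $\sigma_j$.

We use the following consequence of \eqref{eq:visual}. Suppose that two points project to two partner edges, at distances from the common horoball that tend to infinity. Then each point sees the other within $o(\ell)$ of the common tip, where $\ell$ is the visual length of its own edge.

This proves \eqref{eq:point} for $j=0$ if the edges are partners. If they are equal, it holds with $w$ the under tip, because $\sigma$ is deep and so $x_0$ projects far on the over side of $x^*$.

Now assume \eqref{eq:point}, and consider the top edges of $\sigma_{j+1}$ and $\sigma_{j+1}^*$ in the common top polyhedron of generation $j$. If they are partners, then their common tip is within $o(1)$ of $x_j$, and hence of $\zeta$, seen from $x^*$. They are partners again after the next translation, so \eqref{eq:point} holds for $j+1$.

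If they are equal, then $x_{j+1}=x_j$. For $z\in S^2$ we have
\[ \|z-x^*\|_{x_j}\,\|z-x_j\|_{x^*}\asymp e^{-d(x_j,x^*)}=o(\ell_j). \]
By \eqref{eq:prune}, the edge has a tip $z$ at distance at least $\ell_j/\Lambda_{m+j}$ from $w$, seen from $x_j$. So $z$ is within $o(1)$ of $\zeta$, seen from $x^*$. The other tip is then outside $D_{j+1}$, so it is within $o(\ell_j)$ of $x^*$, seen from $x_j$. Hence $\ell_{j+1}\gtrsim\ell_j/\Lambda_{m+j}$, and \eqref{eq:point} holds for $j+1$. In both cases $\sigma_{j+1}^*$ points to $\zeta$.

Regard the bottom chains used to define $Z$ as starting at $\sigma_0$. They are visible from $y$. We have shown that by step $m+N_1$, each differs from the bottom chain of every member of $\cS_{m+N}$. The lemma now follows from Proposition~\ref{prop:diverge}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fat}]
Let $A_n$ be the $\omega_y$--measure of the union of the bottom black disks of $\cS_n$. The sequence $A_n$ is nonincreasing, and $A_0\lesssim1/\Phi$. By Lemmas~\ref{lem:return} and~\ref{lem:gap}, for each $n$ there is an $n'$, independent of the link, with $A_{n'}\le A_n-c/\Phi$, where $c>0$ is universal. After a bounded number of repetitions we obtain a negative measure. Only boundedly many generations are involved, so all the estimates hold simultaneously once $\Phi$ is large. This contradiction shows that $\Phi$ is universally bounded.
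\end{proof}

\section{Long necks}\label{sec:long}

It remains to prove Proposition~\ref{prop:long}. No disk is assumed to be thin here. Instead we make $\sum\eps_g$ small by choosing $x$ and $y$ at random.

\begin{proof}[Proof of Proposition~\ref{prop:long}]
By symmetry we may assume that $Q=P$ is a top polyhedron. Let $P'$ be a bottom polyhedron containing $e$. Choose $T_1$ large in terms of $T_0$, and $T$ large in terms of $T_1$. Divide $I$ into five equal parts, starting at the over end, and choose $x$ and $y$ uniformly in the second and fourth. This gives a $2$--bounded configuration of depth at least $T/5$, with $\ell=\ell'=1$.

For a region $g$ that is not a root, put $w_g=\omega_x(U_g)$ and $w_g'=\omega_y(U_g')$. A regular region has $\eps_g\le2(w_gw_g')^{1/2}$. So $\sum\eps_g=O(1)$, wherever $x$ and $y$ are.

Call $g$ \emph{near} if $\gamma_gy$ projects to the geodesic of $e$ within distance $T_1$ of $x$, and \emph{far} otherwise. Comparing $x$ with the two points of the geodesic at distance $T_1$ from it, we see that the far regions have $\sum\eps_g=O(e^{-T_1})$.

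For fixed $y$, each region is near with probability $O(T_1/T)$. So the sum of $w_g'$ over the near regions has expectation $O(T_1/T)$. For fixed $x$, at most four regions have $w_g\ge1/2$, and for each of these $\eps_g$ has expectation $O(1/T)$. We may therefore choose $x$ and $y$ so that
\[ \sum_{g\text{ near}}\big(\eps_g+(w_gw_g')^{1/2}\big)\le e^{-T_1}. \]
Apply Proposition~\ref{prop:cover} with $E\asymp e^{-T_1}$. With probability close to $1$, it provides an active crossing. Let $g$ be the corner common to its two leading edges.

By Lemma~\ref{lem:active}\eqref{it:gap}, Lemma~\ref{lem:size} and Proposition~\ref{prop:fat}, we have $\lambda^2\lesssim w_g$ and $\lambda'^2\lesssim w_g'$. So by Lemma~\ref{lem:active}\eqref{it:cut} and~\eqref{it:center}, the probability that such a crossing exists with $g$ near is $O(e^{-T_1})$. With probability at least $1/2$, $\alpha$ is constant within $1/100$ of each tip of $e$. Hence there is such a crossing for which $g$ is far, and for which $v_1$ and $v_2$ are not both within $1/100$ of the same tip of $e$.

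As $g$ is far, $z_g$ is within $O(e^{-T_1})$ of a tip of $e$. It is also within $O(\lambda)$ of $v_1$ and $v_2$. So $\lambda\gtrsim1$, and therefore $d(x,p)=O(1)$. By Lemma~\ref{lem:active}\eqref{it:gap}, the segment from $x$ to $\gamma_gy$ begins by following the neck of the leading top edge, within a bounded distance, for length $S-O(1)$. As $g$ is far, it also begins by following $I$ for length $T_1$. Geodesics that stay a bounded distance apart over a long interval are exponentially close in the middle of it. So the leading top edge is the edge required.
\end{proof}

All three propositions of Section~\ref{sec:walls} are now established, and with them Theorem~\ref{thm:main}.

\section{Cusp areas}\label{sec:cusp}

To deduce Theorem~\ref{thm:cusp}, we need to know that different twist regions give different geodesics. For knots this is contained in \cite[Section~7]{LP2}. We include a short proof that also covers links.

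\begin{lemma}\label{lem:distinct}
Two edges with the same pair of tips belong to the same twist region.
\end{lemma}

\begin{proof}
The grid (P4) at a parabolic point is a flat plane in the dual square complex. It is convex, since a $4$--cycle in a simple bipartite graph has no chords. The planes at the two tips meet in a convex subcomplex, which contains the squares dual to the two edges. So it contains a rectangle of squares including both. Hence the edges are joined by a sequence of edges, all with the same tips, in which consecutive terms are sides of a face. The ideal vertices of a face are distinct \cite[Proposition~2.1]{TT}, so each of these faces is a bigon.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cusp}]
Lift the standard cusp of the component to the horoball above height $1$. Each of the $n$ twist regions gives an edge with a tip at $\infty$. By Theorem~\ref{thm:main}, the horoball at its other tip has diameter at least $e^{-L_0}$. By Lemma~\ref{lem:distinct}, these horoballs lie in $n$ different orbits under the stabilizer of $\infty$.

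Horoballs of diameter at least $e^{-L_0}$ with disjoint interiors have centers at least $e^{-L_0}$ apart. So the cusp torus contains $n$ disjoint open disks of diameter $e^{-L_0}$, and its area is at least $\frac\pi4e^{-2L_0}n$. Since the meridian has length $1$, every other slope has length at least this area.
\end{proof}

\end{document}
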